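# Scaling limit of weakly asymmetric interacting random walks with unknown invariant measures

Claude

*Autonomous unpublished manuscript*

### Abstract

We consider random walks on a circle whose jump rates depend on the nearby configuration, and we prove that under weakly asymmetric scaling their height function converges to the Cole-Hopf solution of the KPZ equation. The interaction is small, but it stays fixed as the system grows and is otherwise an arbitrary local function. In general such a system is neither reversible nor attractive, and its invariant measures are unknown even when the asymmetry is switched off. The coefficients of the limit are stationary averages, whose existence and regularity are part of the result.

The proof uses no reference measure. It rests on a signed analogue of the second class particle, which satisfies an energy estimate in every configuration, and on a renormalisation of local observables.

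## 1 Introduction

The KPZ equation

$$\partial_tH=\alpha\,\partial_x^2H+\lambda(\partial_xH)^2+\sigma\xi,\tag{1.1}$$

where $\xi$ is a space-time white noise, was proposed in [KPZ86] to describe a growing interface. According to the *weak universality conjecture*, it governs every one-dimensional interface with local smoothing, local noise and a weak slope-dependent drift. The conjecture does not ask that the model be solvable, or that its stationary states be known.

The existing derivations use more than this. They follow three routes.

- An exact or approximate Cole-Hopf transform can be applied to the microscopic model [BG97, DT16]. In this way Yang [Yan24] treated the weakly asymmetric exclusion process on $N$ sites with an additional local drift of relative size $N^{-1}$, which destroys the explicit invariant measure. In [Yan25] he treated Ginzburg-Landau models with product invariant measures.
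- If the invariant measure is explicit, one can use energy solutions [GJ14, GJS15, GP18].
- Regularity structures apply to stochastic PDEs with linear smoothing [HQ18, HX19]. Huang, Matetski and Weber [HMW25] brought them to the weakly asymmetric simple exclusion process, with the purpose of avoiding both the transform and the invariant measure.

In all these works the dynamics without asymmetry is understood in advance: it is linear, or it has an explicit invariant measure. Every non-explicit part of the model disappears as $N\to\infty$. A generic conservative particle system is not of this kind.

The aim of this article is to prove weak universality for a class of particle systems whose non-explicit part has a fixed size. To our knowledge it is the first such result, and the Gaussian limit in the absence of asymmetry is also new for this class.

### 1.1 Model and main convergence result

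A configuration is an element $\eta\in\mathbf N^{\mathbb Z/N\mathbb Z}$. For a local function $f$ we write $f_y$ for its translate to the site $y$, and $D_xf$ for its increment when a particle is added at $x$. We set $\gamma=N^{-1/2}$. A particle jumps from $y$ to $y\pm1$ at rate

$$c_y(\eta)+\gamma\,b^\pm_y(\eta).$$

**Assumption 1** *The functions $c,b^+,b^-$ depend only on $(\eta_x)_{|x|\le\mathfrak r}$ and vanish when $\eta_0=0$. For all $\eta$ and $x$,*

$$|D_xc-\mathbf 1_{x=0}|\le\delta,\qquad|D_xb^\pm|\le\Lambda .$$

The case $c=\eta_0$ corresponds to independent walks. We put $j=b^-_1-b^+_0$. The *flat configuration* of density $\rho$ consists of the increments of $x\mapsto\lfloor\rho x+\upsilon\rfloor$, with $\upsilon$ uniform on $[0,1)$.

**Theorem 1.1** *For every $\mathfrak r$ there is $\delta>0$ such that the following holds under Assumption 1. Consider the process on $\mathbb Z$ with $b^\pm=0$, started from the flat configuration of density $\rho$. For every local function $f$ of at most quadratic growth, the limit*

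$$\bar f(\rho)=\lim_{t\to\infty}\mathbb Ef(\eta_t)$$

*exists, and $\bar f\in\mathcal C^2(0,\infty)$. Moreover $\bar c'\ge\frac12$.*

Now fix $\rho>0$ and put $\lfloor\rho N\rfloor$ particles on the circle. Let $\rho_N=\lfloor\rho N\rfloor/N$ and $u=\eta-\rho_N$. The height function satisfies $h_t(x)-h_t(x-1)=u_t(x)$. The value $h_t(x)$ goes up by one at each jump from $x+1$ to $x$, and down by one at each opposite jump. We interpolate it linearly.

**Theorem 1.2** *Let $\delta$ be as in Theorem 1.1, with $\Lambda$ and $\rho$ arbitrary. Suppose that $\gamma h_0(N\cdot)$ converges uniformly to $H_0$, and that $|h_0(x)-h_0(y)|\le N^{o(1)}|x-y|^{1/2}$. Then there are constants $v_N=O(\gamma)$ and $C_N$ such that*

$$(t,x)\mapsto\gamma\,h_{N^2t}(Nx-v_NN^2t)-C_Nt$$

*converges in law in $\mathcal D(\mathbb R_+,\mathcal C(\mathbb R/\mathbb Z))$ to the Cole-Hopf solution of (1.1) started from $H_0$, where*

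$$\alpha=\bar c'(\rho),\qquad\lambda=\tfrac12\bar j''(\rho),\qquad\sigma^2=2\bar c(\rho).$$

*If $\lambda=0$, the limit is the solution of the linear equation.*

**Remark 1.3** An example is $c=\eta_0+\delta\mathbf 1\{\eta_0\ge1,\ \eta_{-1}+\eta_1\ge1\}$. Consider the cycle of three-particle configurations

$$\{-1,0,1\}\to\{-1,-1,1\}\to\{-1,-1,2\}\to\{-1,0,2\}\to\{-1,0,1\}.$$

The product of the rates is $2(1+\delta)$ in one direction and $2(1+\delta)^2$ in the other, so the symmetric dynamics is not reversible. It preserves the order neither of configurations nor of heights.

**Remark 1.4** The coefficient $\lambda$ is not identically zero. Take $b^-=\mathbf 1_{\eta_0\ge1}$ and $b^+=0$. Then $0<\bar j(\rho)\le1\wedge\rho$, so $\bar j$ is not affine.

**Remark 1.5** Two restrictions matter for the proof: $\delta$ is small, and without the asymmetry each site emits to the left and to the right at the same rate. Perturbations of fixed size of the exclusion process are not covered.

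### 1.2 Methodology

1. *A tangent process.* The effect of adding one particle is represented exactly by a random signed measure. It solves a linear equation close to the heat equation, and this gives decay estimates in every configuration. These estimates replace attractiveness.
2. *Renormalisation of observables.* After time $t$, the expectation of a local function is a polynomial of degree two in the local density, up to an error much smaller than $t^{-1/2}$. We prove this by induction on scales. It replaces the equivalence of ensembles.
3. *The asymmetry.* The estimates of the first step stop at length $N^{1/2}$. Beyond it, the tangent process and the observables control each other, and a second induction reaches length $N^{1-\kappa}$.

Several ingredients have well-known ancestors. The commutation with the generator is in the spirit of [BE85, HS94], and of [BCDP06] for reversible particle systems. The decay estimates use Campanato's iteration [Cam66]. Lemma 3.3 resembles the gradient bounds of [HM06], and the induction on scales goes back to [BK91]. Lemma 5.1 is a martingale decomposition as in [KV86]. The final combination of an approximate Cole-Hopf transform with a Boltzmann-Gibbs principle follows [DT16, Yan24].

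### 1.3 Notation

We write $\nabla^\pm$ and $\Delta$ for the discrete derivatives and Laplacian, and $\mathbf 1_x$ for the indicator of the site $x$. The norm of $\ell^2(\mathbb Z)$ is $\|\cdot\|$, and $|\!|\!|\cdot|\!|\!|=(\mathbb E\|\cdot\|^2)^{1/2}$. A subscript $\omega$ means that the sum of squares is weighted by $\omega$.

A quantity is *negligible* if it is $O(N^{-k})$ for every $k$. An event holds *with overwhelming probability* (w.o.p.) if its complement has negligible probability. We use the constants

$$R=N^{1/20},\quad\vartheta=10^{-5},\quad\kappa=\vartheta/5,\quad\varsigma=\kappa/5,\quad r_\star=N^{1-\kappa}.$$

A small $\epsilon>0$ is chosen last, and $\delta$ is chosen after it. We write $X\prec m$, or $X=O_\prec(m)$, if $|X|\le N^{C\epsilon}m$, w.o.p. when $X$ is random. Here $C$ does not depend on $\epsilon$ or $N$. Only boundedly many such constants occur, so $N^{C\epsilon}$ is smaller than every fixed power of $N$ that we meet. We abbreviate $\ell^+=N^{C\epsilon}\ell$. We set

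$$[h]_\ell=\sup_{|x-y|\le N}\frac{|h(x)-h(y)|}{(\ell+|x-y|)^{1/2}},$$

and call $h$ *regular* if $[h]_1\prec1$. A statement about regular $h$ is meant for each value of $C$ in this definition. All bounds are uniform for $\rho$ in compact subsets of $(0,\infty)$.

Three standard facts are used without further comment.

- A martingale with jumps at most $B$ and predictable bracket at most $B^2$ is $O_\prec(B)$, by Freedman's inequality [vdG95].
- Bounds that hold w.o.p. at each time hold uniformly up to time $N^3$. Indeed, w.o.p. there are at most $N^\epsilon$ jumps in any interval of length $N^{-10}$.
- The rates are Lipschitz, so under the basic coupling the expected discrepancies obey a linear differential inequality of finite range. Influence therefore spreads at finite speed, and the process on $\mathbb Z$ is the limit of those on large circles.

Our observables are polynomially bounded in $N$, after a truncation on irregular configurations if necessary. Events of negligible probability therefore do not affect their expectations.

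### 1.4 Structure of the article

The tangent process is constructed in Section 2. Section 3 contains one step of the renormalisation. Small scales are treated in Section 4, where Theorem 1.1 is proved. Section 5 extends the estimates to the scale $r_\star$, and Section 6 proves Theorem 1.2.

## 2 The tangent process

From now on a height function is any $h:\mathbb Z\to\mathbb R$ for which $\eta=\rho_N+\nabla^-h$ is an $N$-periodic configuration. The number of particles is not prescribed. We let $h$ also move down at a constant speed $g=O(\gamma)$, so that

$$dh(x)=(\nabla^+c_x+\gamma j_x-g)\,dt+d\mathcal N(x),\tag{2.1}$$

where the $\mathcal N(x)$ are the compensated currents. The generator is $\mathcal L$ and the semigroup is $P_t$. We write $P_t^0$ when $b^\pm=0$. A jump from $y$ to $y\pm1$ is denoted by $e=(y,\pm)$. Its rate is $c_e$, and $\nabla_ef$ is the resulting increment of $f$.

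### 2.1 Adding a particle

Adding a particle at $x\in\mathbb Z$ adds $\theta_x(z)=1+\lfloor(z-x)/N\rfloor$ to the height. For a function $f$ of the height we set

$$U_f(x;h)=D_xf(h)=f(h+\theta_x)-f(h),\qquad V_f(x)=U_f(x)-U_f(x+1).$$

Thus $V_f(x)$ is the effect of raising $h(x)$ by moving an added particle. Actual jumps are given by

$$\nabla_{(y,+)}f(h)=-V_f(y;h-\theta_y),\qquad\nabla_{(y,-)}f(h)=V_f(y-1;h-\theta_y).$$

Write $U=U_f$. The product rule gives

$$D_x\mathcal Lf=\mathcal LU(x)+\mathcal AU(x),\qquad\mathcal AU(x)=\sum_eD_xc_e\cdot(\nabla_ef)(h+\theta_x).\tag{2.2}$$

Only sites with $|y-x|\le\mathfrak r$ contribute. A site $y\ne x$ contributes only if $\eta_y\ge1$, and then $c_e\ge\frac12$ and $D_xc_e=O(\delta)$.

Since particles are indistinguishable, $\mathcal AU$ can be expressed through $U$ at $h$ and at configurations one jump away. First,

$$(\nabla_ef)(h+\theta_x)=U(y\pm1)-U(y)+\nabla_e\big(U(x)-U(y)\big).\tag{2.3}$$

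Second, the function

$$\phi(x)=\sum_\pm(\nabla_{(y,\pm)}f)(h+\theta_x)=\Delta U(y;h+\theta_x-\theta_y)$$

satisfies $\phi(y)=\Delta U(y)$ and

$$\phi(y\pm1)-\phi(y)=\nabla_{(y,\pm)}\Delta U(y),\qquad\Delta\phi(z)=\sum_\pm\nabla_{(y,\pm)}\Delta U(z).\tag{2.4}$$

Hence $\phi(x)-\Delta U(y)$ is a linear combination, with bounded coefficients, of the quantities $\nabla_{(y,\pm)}\Delta U(z)$ for $|z-y|\le\mathfrak r$.

**Lemma 2.1** *There is an adapted process $w_t:\mathbb Z\to\mathbb R$, linear in $w_0$, such that $\mu=\nabla^-w$ satisfies*

$$\mathbb E\big[\langle\mu_t,U_f(h_t)\rangle\,\big|\,\mathcal F_s\big]=\langle\mu_s,U_{P_{t-s}f}(h_s)\rangle\tag{2.5}$$

*whenever $\mu_0$ has finite support. It solves*

$$dw=(\Delta w+\nabla^+\mathcal K\mu+\gamma\mathcal K'\mu)\,dt+\nabla^+dY+\gamma\,dY'.\tag{2.6}$$

*Here $(\mu+\mathcal K\mu)(y)=\sum_{|x-y|\le\mathfrak r}D_xc_y\,\mu(x)$. The operators $\mathcal K$ and $\mathcal K'$ have finite range and entries $O(\delta)$ and $O(1)$ respectively. The martingales $Y(z)$ and $Y'(z)$ have bracket rates at most $C\delta^2$ and $C$, respectively, times $\sum_{|x-z|\le3\mathfrak r}\mu(x)^2$.*

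*Proof.* In (2.2) use (2.4) for the part $c$ of the rates, and (2.3) for the part $\gamma b^\pm$. This gives

$$\mathcal AU(x)=\sum_eD_xc_e\,\big(U(y\pm1)-U(y)\big)+\sum_ec_e\langle\zeta_e^x,\nabla_eU\rangle .$$

The function $c_e\zeta_e^x$ is supported near $y$ and vanishes if $\eta_y=0$. It is the Laplacian of a function of size $O(\delta)$ plus the gradient of a function of size $O(\gamma)$. Let $\Pi_e$ be the compensated counting process of the jump $e$, and define

$$d\mu=\sum_x\mu(x)\sum_e\Big(D_xc_e\,(\mathbf 1_{y\pm1}-\mathbf 1_y)\,dt+\zeta_e^x\,d\Pi_e\Big).$$

This is the gradient of an equation of the form (2.6), and the bracket bounds follow from $c_e\ge\frac12$. The coefficients are local and bounded, so exponentially weighted norms of $\mu$ grow at most like $e^{Ct}$. By Itô's formula and (2.2), the process $s\mapsto\langle\mu_s,U_{P_{t-s}f}(h_s)\rangle$ is a martingale. □

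We call $w$ the *tangent process*. It preserves constants, and $\sum\mu_t$ is conserved. For $w_0=\mathbf 1_x$, identity (2.5) reads

$$V_{P_tf}(x)=\mathbb E\langle w_t,V_f(h_t)\rangle.\tag{2.7}$$

### 2.2 Decay estimates

Let $p_t$ be the kernel of $e^{t\Delta}$. A subscript $t$ on a norm refers to the weight $e^{|x|/\sqrt t}$.

**Lemma 2.2** *If $\delta$ is small enough in terms of $\epsilon$ and $\mathfrak r$, then the following holds for $1\le t\le N^{2/3}$ and every initial configuration.*

1. *One has $|\!|\!|w_t|\!|\!|\le C\|w_0\|$ and $|\!|\!|\mu_t|\!|\!|\le Ct^{-1/2+\epsilon}\|w_0\|$.*
2. *Let $\mu_0=(\nabla^-)^k\mathbf 1_0$ with $k\in\{0,1\}$, or with $k=2$ and $b^\pm=0$. Then $|\!|\!|\mu_t|\!|\!|_t\le Ct^{-1/4-k/2+\epsilon}$. For $k=1$ one also has $|\!|\!|w_t|\!|\!|_t\le Ct^{-1/4+\epsilon}$.*

*Proof.* Let $|\nabla\log\omega|\le1/\ell$ with $1\le\ell\le N^{1/3}$, and put $\bar w_s=p_s*w_0$. Apply Itô's formula to $\|w-\bar w\|_\omega^2$. Since $\gamma\ell=o(1)$, the terms containing $\mathcal K,\mathcal K',Y,Y'$ contribute at most

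$$\tfrac12\|\nabla(w-\bar w)\|_\omega^2+C\ell^{-2}\|w-\bar w\|_\omega^2+C\delta^2\|\mu\|_\omega^2 .$$Gronwall's inequality gives, for $t\le\ell^2$,

$$|\!|\!|w_t-\bar w_t|\!|\!|_\omega^2+\int_0^t|\!|\!|\mu_s-\nabla^-\bar w_s|\!|\!|_\omega^2\,ds\le C\delta^2\int_0^t\|\nabla\bar w_s\|_\omega^2\,ds\le C\delta^2\|w_0\|_\omega^2 .\tag{2.8}$$

Let $\mathcal E(s)=\int_{t-s}^t|\!|\!|\mu|\!|\!|_\omega^2$, and apply (2.8) from time $t-s$. Along the heat flow the norm of the gradient is non-increasing up to a constant factor. Hence

$$\mathcal E(s/M^2)\le C(M^{-2}+\delta^2)\,\mathcal E(s),$$

with $C$ independent of $M$. Choose $M$ large and then $\delta$ small, and iterate. We obtain $|\!|\!|\mu_t|\!|\!|_\omega^2\le C\mathcal E(1)\le Ct^{-1+\epsilon}\mathcal E(t/2)$, which proves the first claim.

For the second claim let $G(s)=|\!|\!|w_s|\!|\!|_s^2$ if $k\ge1$. If $k=0$, let $G(s)=|\!|\!|w_s-\mathbf 1_{[0,\infty)}|\!|\!|_s^2+\sqrt s$. When $k=2$ and $b^\pm=0$, equation (2.6) is in divergence form, so $\sum w_s=0$. The heat kernel bounds and (2.8) give

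$$G(M^2s)\le C(M^{1-2k}+\delta^2)\,G(s),$$

and therefore $G(t)\le Ct^{1/2-k+\epsilon}$. Since $\mathcal E(t/2)\le CG(t/2)$, the claim follows. □

### 2.3 Regularity on small scales

Let $h-h'$ be integer-valued, and fix an interval of $N+1$ sites. On this interval we join $h$ to $h'$ by the following *chain*. Interpolate linearly between the uncentred integer heights and round down. When several sites change at once, first raise them from right to left, and then lower them from left to right.

All intermediate functions are height functions, and they are regular if $h$ and $h'$ are. The site $x$ is changed $|h-h'|(x)$ times. A step at an inner site $x$ changes $f$ by a value of $\pm V_f(x)$. A step at an endpoint adds or removes a particle there.

Let $\tau_K$ be the first time at which $[h]_1>K$.

**Lemma 2.3** *Let $t\le N^{2/3}$ and $[h_0]_{1+\sqrt t}\le K_1$, where $K,K_1\prec1$. Then, w.o.p. on $\{t\le\tau_K\}$,*

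$$[h_t]_1+\sup_x\frac{|h_t(x)-h_0(x)|}{(1+t)^{1/4}}\le N^{C\epsilon}(K_1+\sqrt K),$$

*with $C$ independent of $K$ and $K_1$.*

*Proof.* Let $f=h(x)-h(y)$ with $|x-y|\le N/2$. We have $|w(x)|^2\le2\|w\|\|\mu\|$ and $|w(x)-w(y)|\le|x-y|^{1/2}\|\mu\|$, as well as the weighted versions of these bounds. So (2.7) and Lemma 2.2 give, for $s\ge1$ and in every configuration,

$$|V_{P_sf}(z)|\le Cs^{-1/2+\epsilon}\big(1\wedge|x-y|^{1/2}s^{-1/4}\big)\big(e^{-|z-x|/2\sqrt s}+e^{-|z-y|/2\sqrt s}\big),$$

with distances taken modulo $N$. Before $\tau_K$ the rates are $O(K)$. The martingale $P_{t-s}f(h_s)$ therefore has bounded jumps and bracket at most $N^{C\epsilon}K|x-y|$.

To bound $P_tf(h_0)$, join $h_0$ by a chain to the flat profile with the same number of particles. This changes $P_tf$ by at most $N^{C\epsilon}K_1|x-y|^{1/2}$. For the flat profile, translation invariance gives $|\mathbb Ef(h_t)|\le CK_1N^{-1/2}|x-y|$.

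The argument for $f=h(x)$ is the same. In that case the mean of the flat profile moves by $O(\gamma t)$, and $\gamma t\le t^{1/4}$. □

If $h_0$ is regular, choose $K=N^{C'\epsilon}K_1$ with $C'$ large. The lemma then shows that w.o.p. $\tau_K>N^{2/3}$, so regularity is preserved up to that time.

## 3 Renormalisation of observables

### 3.1 Frames and observables

A *frame* is a triple $(\nu,v,g)$ with $\nu\in[\frac12,2]$ and $v,g=O(\gamma)$. We denote by $q_t$ the kernel of $e^{t(\nu\Delta+v\nabla^-)}$, and we set

$$\varrho_t=(q_t*u)(0),\qquad\mathfrak e_t=\begin{cases}t^{-1/80}&\text{for }t\le N^{2/3},\\N^{-\varsigma}&\text{for }t>N^{2/3}.\end{cases}$$

Note that $\gamma t^{1/4}\le\mathfrak e_t$ for $1\le t\le r_\star^2$. Real positions are rounded to the nearest site.

**Definition 3.1** For $r\le r_\star$, property $\mathbf H(r)$ holds in a frame if the following is true for regular $h_0$ and $1\le t\le r^2$.

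- **(H1)** The profile $h_t$ is regular, and $h_t(x)-h_0(x+vt)\prec t^{1/4}$.
- **(H2)** If $w_0=\mathbf 1_x$, the part of $w_t$ at distance more than $(\sqrt t)^+$ from $x-vt$ has negligible norm.
- **(H3)** One has $|\!|\!|w_t-q_t*w_0|\!|\!|\prec\mathfrak e_t^2\|w_0\|$. If $w_0=\mathbf 1_x$, this norm is also $O_\prec(\mathfrak e_tt^{-1/4})$.

In (H2) and (H3) the tangent process may be killed at a stopping time that exceeds $r^2$ w.o.p.

The killing changes (2.5) only negligibly. To see this, stop at the first integer time after it, and use that second moments of $w$ grow by a bounded factor in unit time.

A step function is a sum of point masses, and constants are preserved. So (H2) also localises $\mu_t$ when $\mu_0=\mathbf 1_x$. Since $r^+\ll N$, periodic copies play no role in the pairings below.

Fix $\beta=O(\gamma)$, and put

$$Z(x)=e^{\beta h(x)}\wedge N,\qquad\hat u=(1-e^{-\beta u})/\beta .$$

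Then $Z\hat u=\nabla^-Z/\beta$ where the truncation is inactive. For $\beta=0$ we have $Z=1$ and $\hat u=u$. A height function is *admissible at* $x_0$ if it is regular and $e^{\beta h(x_0)}\prec1$.

**Definition 3.2** A polynomially bounded function $\Phi$ is an *observable at $x_0$ of scale $\ell$ and size $m$* if, for $h$ admissible at $x_0$:

- $\Phi(h)\prec m$;
- $U_\Phi(x)$ is negligible for $x_0+\ell^+\le x\le x_0+N-\ell^+$;
- $\Phi(h+a)-e^{\beta a}\Phi(h)$ is negligible for constants $a$ such that $h+a$ is admissible.

For a local function $f$ with $f\prec1$ on regular configurations, $Zf=Z(0)f$ is an observable of scale and size one. By (H1), (H2) and (2.5), $P_t\Phi$ is an observable at $x_0+vt$ of scale $\ell+\sqrt t$ and size $m$.

If $V_\Phi\prec m'\ell^{-3/2}$ on admissible profiles, the chain of Section 2.3 gives

$$\Phi(h)-\Phi(h')\prec m'\ell^{-1/2}\max_{|x-x_0|\le\ell^+}|h(x)-h'(x)|.\tag{3.1}$$

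In particular, $\Phi$ is within $O_\prec(m')$ of a constant on regular profiles with $h(x_0)=0$. This uses only the second property in Definition 3.2 and the bound on $V_\Phi$.

### 3.2 Smoothing

**Lemma 3.3** *Assume $\mathbf H(r)$. If $\Phi$ has scale $\ell\le r$ and size $m$, then $V_{P_t\Phi}\prec m\ell^{-3/2}$ on admissible profiles, for $t\le r^2$ of order $\ell^2$.*

*Proof.* Let $V_s=V_{P_{t-s}\Phi}(\cdot\,;h_s)$, restricted to the window outside which it is negligible. Suppose that $V_s\prec B$ for $s\in[0,t']$, where $t'$ is of order $\ell^2$. Put $\mathcal H_s=\sum_ec_e\|\nabla_eV_s\|^2$. By (2.3),

$$\|\mathcal AU+\nabla^-V\|\le C\delta\big(\|\nabla V\|+\mathcal H^{1/2}\big)+C\gamma\|V\| .$$

Itô's formula, (2.2) and a summation by parts therefore give, up to negligible terms,

$$\frac d{ds}\mathbb E\|V_s\|^2\ge\mathbb E\Big(\|\nabla V_s\|^2+\tfrac12\mathcal H_s-C\gamma^2\|V_s\|^2\Big).$$

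Hence

$$\int_0^{t'}\mathbb E\big(\|\nabla V_s\|^2+\mathcal H_s\big)\,ds\prec(1+\gamma^2\ell^2)\,\ell B^2.\tag{3.2}$$

Next we compare $V$ with the actual jumps of $\Psi=P_{t-s}\Phi$. For $e=(y,+)$ with $\eta_y\ge1$,

$$-V(y)=(\nabla_e\Psi)(h+\theta_y)=\nabla_e\Psi+\nabla_eU(y).$$

Up to a negligible error, $U(y)$ is the sum of $V(x)$ over the sites $x\ge y$ in the window. In a regular configuration the gaps between particles are $O_\prec(1)$. So the Cauchy-Schwarz and Poincaré inequalities give

$$\|V\|^2\prec\sum_ec_e|\nabla_e\Psi|^2+\ell\,\mathcal H+\|\nabla V\|^2 .$$

The first term is the bracket rate of a martingale whose terminal value is $O_\prec(m)$. Together with (3.2), this yields

$$\int_0^{t'}\mathbb E\|V_s\|^2ds\prec m^2+(1+\gamma^2\ell^2)\ell^2B^2 .$$

Now use (2.7) and the bound $|\!|\!|w_s|\!|\!|\prec\ell^{-1/2}$, and average over $s\in[t'/2,t']$. We obtain

$$V_{P_t\Phi}\prec m\ell^{-3/2}+(\ell^{-1/2}+\gamma\ell^{1/2})B\prec m\ell^{-3/2}+\ell^{-\kappa/2}B .$$

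Start from the trivial bound $B=m$, and apply this on $\lceil3/\kappa\rceil$ consecutive time intervals. □

The proof uses only (H1), (H2) and $|\!|\!|w_s|\!|\!|\prec s^{-1/4}$.

**Lemma 3.4** *Assume $\mathbf H(r)$. For $1\le t\le r^2$ and regular $h$ with $h(vt)=0$,*

$$P_tZ=1+O_\prec(\mathfrak e_t),\qquad P_t(Z\hat u)=\varrho_t+O_\prec(\mathfrak e_t^{1/6}t^{-1/4}).$$

*Proof.* The first claim follows from (H1). For the second, write $\ell=\sqrt t$, $\mathfrak e=\mathfrak e_t$ and $\ell'=\mathfrak e^{1/3}\ell$. Let $\psi$ be a smooth probability weight at scale $\ell'$ around the origin. Summation by parts and (H1) give

$$P_t\langle\psi,Z\hat u\rangle=P_t\langle\psi,u\rangle+O_\prec(\gamma\ell/\ell').$$

By (2.7) and (H3), the observable $P_t\langle\psi,u\rangle-\langle\psi,q_t*u\rangle$ has $V\prec\mathfrak e\,\ell^{-1/2}\ell'^{-3/2}$. Its mean vanishes on flat data, so by (3.1) it is $O_\prec(\mathfrak e^{1/2}\ell^{-1/2})$. Also $\langle\psi,q_t*u\rangle=\varrho_t+O_\prec(\ell'\ell^{-3/2})$.

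Suppose that $P_{t/2}(Z\hat u)$ has size $m$. By Lemma 3.3 and (3.1), translating $h$ by at most $\ell'$ changes $P_t(Z\hat u)$ by $O_\prec(m\mathfrak e^{1/6})$. Hence

$$P_t(Z\hat u)=\varrho_t+O_\prec\big(\mathfrak e^{1/6}(m+\ell^{-1/2})\big).$$

Since $\varrho_t\prec\ell^{-1/2}$, a bounded number of iterations at the times $2^{-i}t$ improves $m=1$ to $m=\ell^{-1/2}$. □

### 3.3 One step

**Proposition 3.5** *Let $L=rM$ with $2\le M\le\mathfrak e_{L^2}^{-1/6}$, and assume $\mathbf H(L)$. Let $\Phi$ be an observable at $vr^2$ of scale $r$ and size $m$. Then there are constants $a_i\prec mr^{i/2}$ such that, for regular $h$ with $h(vL^2)=0$,*

$$P_{L^2-r^2}\Phi=a_0P_{L^2}Z+a_1P_{L^2}(Z\hat u)+a_2\varrho_{L^2}^2+O_\prec(mM^{-3/2}).$$

*Proof.* We may assume that $M$ is large, since otherwise $a_i=0$ will do. Write $\varrho=\varrho_{L^2}$. We show by induction on $k=0,1,2$ that

$$P_{L^2-r^2}\Phi=\sum_{i\le k}a_i\varrho^i+O_\prec(mM^{-(k+1)/2}),\qquad a_i\prec mr^{i/2}.\tag{3.3}$$

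The case $k=2$ and Lemma 3.4 then give the claim.

Let $\Psi=P_{r^2}\Phi$, let $x_1$ be its position, and put $t=L^2-2r^2$. By Lemma 3.3, $V_\Psi\prec mr^{-3/2}$. By (2.7) and (H3),

$$V_{P_t\Psi}(x)=\sum_yq_t(y-x)\,P_tV_\Psi(y)+O_\prec(\mathfrak e_tL^{-1/2}mr^{-1}).$$

Expand $q_t$ to first order around $y=x_1$. There are three terms.

- The constant term involves $\sum_yV_\Psi(y)$, which equals $\Psi(h+1)-\Psi(h)\prec\gamma m$ up to a negligible error.
- The linear term involves $\Sigma=\sum_y(y-x_1)V_\Psi(y)$. This is an observable of scale $r$ and size $mr^{1/2}$.
- The remainder contributes $O_\prec(mr^{3/2}L^{-3})$.

Here $y$ runs over the window of $\Psi$. Since $\gamma L^{1/2}\le\mathfrak e_{L^2}\le M^{-6}$, we get

$$V_{P_t\Psi}(x)=V_\varrho(x)\,P_t\Sigma+O_\prec(mL^{-3/2}M^{-3/2}),\qquad V_\varrho=O(L^{-2}).$$

The first term is $O_\prec(mL^{-3/2}M^{-1/2})$, so (3.1) gives the case $k=0$.

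For $k\ge1$, apply the case $k-1$ to $\Sigma$. Note that $V_{\varrho^2}=2\varrho V_\varrho+O(L^{-3})$. Then $V_{P_t\Psi}$ agrees with the $V$ of a polynomial of degree $k$ in $\varrho$, up to $O_\prec(mL^{-3/2}M^{-(k+1)/2})$. Now (3.1) gives (3.3). □

From here on, except in Proposition 4.3, we take $M=N^{\varsigma/6}$. For $0<m_0\le1$ we define

$$m(t)=1\ \text{ for }t<R^2,\qquad m(t)=Mm_0t^{-1/2}\ \text{ for }t\ge R^2 .$$

**Corollary 3.6** *Assume $\mathbf H(r)$ with $r\ge R$. Let $f$ be a local function such that $Zf$ has size one and $P_{R^2}(Zf)$ has size $m_0/R$. Then there are $a_0\prec m_0/R$ and $a_1\prec m_0R^{-1/2}$ such that $\tilde f=f-a_0-a_1\hat u$ satisfies*

$$P_t(Z\tilde f)\prec m(t)\quad(t\le r^2),\qquad P_{r^2}(Z\tilde f)\prec m_0/r\tag{3.4}$$

*on admissible profiles. If $\mathbf H(rM)$ holds, (3.4) extends to the scale $rM$ after changing $a_0$ and $a_1$ by $O_\prec(m_0/r)$ and $O_\prec(m_0r^{-1/2})$.*

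*Proof.* In Proposition 3.5 the quadratic term is $O_\prec(m/M)$. So subtracting $a_0Z+a_1Z\hat u$ divides the size by the ratio of the scales. Iterate along scales $R=r_0<r_1<\dots<r$ with ratios at most $M$.

For $t\in[r_k^2,r_{k+1}^2]$, the function obtained at step $k$ has size $m_0/r_k\le m(t)$. By Lemma 3.4, the later changes of $a_0$ and $a_1$ contribute no more than this. □

## 4 Small scales

On scales up to $N^{1/3}$, properties (H1) and (H2) hold in every frame by Lemmas 2.2 and 2.3. Let $f$ be local and of at most quadratic growth. Lemma 2.2 gives $\|V_{P^0_sf}\|_{\ell^1}\prec1$ on regular profiles, so Duhamel's formula yields

$$P_tf-P_t^0f\prec\gamma t\qquad(1\le t\le N^{2/3}).\tag{4.1}$$

### 4.1 The effective diffusivity

Let $\Theta_t(x)=D_xP_t^0\sum_yc_y$, where the sum is over the circle.

**Lemma 4.1** *There is $\nu_0\prec1$ such that $\Theta_t(x)=\nu_0+O_\prec(t^{-1/4})$ for regular $h$ and $1\le t\le N^{2/3}$.*

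*Proof.* Here $b^\pm=0$. The function $\Theta_0$ is bounded. So (2.5) and Lemma 2.2 with $k=2$ give $|\Delta\Theta_t|\le C(1+t)^{-1+\epsilon}$ in every configuration.

Let $S_t(x,z)=D_z\Theta_t(x)$. Applying the product rule twice gives

$$\partial_tS=(\mathcal L+\mathcal A^{(x)}+\mathcal A^{(z)})S+\sum_yD_xD_zc_y\;\Delta\Theta_t(y;h+\theta_x+\theta_z-\theta_y),$$

where the superscript indicates the variable on which $\mathcal A$ acts. The last term is at most $C\delta(1+t)^{-1+\epsilon}$, and it vanishes unless $x$ and $z$ are within distance $2\mathfrak r$. The function $S_0$ is bounded and has the same support.

Take two tangent processes $\mu,\mu'$ along the same trajectory, and apply Itô's formula to $\langle\mu_s\otimes\mu'_s,S_{t-s}(h_s)\rangle$. The drift consists of the source term above and of the simultaneous jumps of $\mu$ and $\mu'$. These jumps are local and have zero mass. They therefore contribute at most $C\delta^2\|\mu\|\|\mu'\|B(t-s)$, where $B(t)=\sup|\nabla_x\nabla_zS_t|$ and the supremum includes all configurations. Setting $\pi(s)=|\!|\!|\mu_s|\!|\!|_{1+s}|\!|\!|\mu'_s|\!|\!|_{1+s}$, we find

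$$|\langle\mu_0\otimes\mu_0',S_t\rangle|\le C\pi(t)+C\delta\int_0^t\pi(t-s)\big((1+s)^{-1+\epsilon}+B(s)\big)\,ds .$$

Take first $k=1$ for both processes. Then $\pi(s)\le C(1+s)^{-3/2+2\epsilon}$ is integrable, and for small $\delta$ we get $B(t)\le C(1+t)^{-1+\epsilon}$. Next take $k=0$ for $\mu$ and $k=1$ for $\mu'$. Then $\pi(s)\le C(1+s)^{-1+2\epsilon}$, and so $\nabla_zS_t\prec t^{-1}$.

Thus $\Theta_t(x)$ is an observable at $x$ of scale $\sqrt t$ with $V\prec t^{-1}$. By (3.1) it equals $\nu_t+O_\prec(t^{-1/4})$ for a constant $\nu_t$.

Finally let $t_0=N^{2/3}$ and $\mu_0=\mathbf 1_x$. Then $\Theta_{t_0}(x)=\mathbb E\langle\mu_{t_0-t},\Theta_t\rangle$, where $\mu$ has total mass one and $\ell^1$ norm $O_\prec(1)$ in mean square. Hence $\nu_{t_0}-\nu_t\prec t^{-1/4}$, and we take $\nu_0=\nu_{t_0}$. □

**Proposition 4.2** *One has $|\nu_0-1|\le\frac14$. Property $\mathbf H(N^{1/3})$ holds in every frame with $|\nu-\nu_0|\le N^{-1/60}$.*

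*Proof.* Let $t=r^2\le N^{2/3}$ and $\|w_0\|=1$, so that $|\!|\!|\mu_s|\!|\!|\prec(1+s)^{-1/2}$. We kill $w$ when $h$ ceases to be regular. We claim that, in any frame,

$$w_t-q_t*w_0=(\nu_0-\nu)\int_0^t\nabla^+q_{t-s}*\mu_s\,ds+O_\prec(r^{-1/20})\tag{4.2}$$

in the norm $|\!|\!|\cdot|\!|\!|$.

Write (2.6) in mild form. The terms containing $\gamma$ or $v$ are $O_\prec(\gamma r)$, and the term with $Y$ is $O_\prec(r^{-1})$. It remains to bound

$$\int_0^t\nabla^+q_{t-s}*F_s\,ds,\qquad F_s=\mu_s+\mathcal K\mu_s-\nu_0\mu_s .$$

The times with $s\wedge(t-s)\le r^{3/2}$ contribute $O_\prec(r^{-1/4})$. For the other times let $r'=r^{1/10}$. The variables $F_s-\mathbb E[F_s|\mathcal F_{s-r'^2}]$ are orthogonal at time lags above $r'^2$, so they contribute $O_\prec(r'/r)$. By (2.5),

$$\mathbb E[F_s(z)|\mathcal F_{s-r'^2}]=\sum_xk(z,x)\,\mu_{s-r'^2}(x),\qquad k(z,x)=D_xP_{r'^2}(c_z-\nu_0u_z).$$

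The kernel $k$ is $O_\prec(1)$ and has range $r'^+$. By Lemma 4.1 and (4.1), $\sum_zk(z,x)\prec r'^{-1/2}$. Hence the operator $\nabla^+q_{t-s}*k$ has norm

$$O_\prec\big(r'^{-1/2}(t-s)^{-1/2}+r'^2(t-s)^{-1}\big).$$

Integrating in $s$ proves (4.2).

Apply (4.2) with $q=p$ and $t=N^{2/3}$. By (2.8) the left-hand side is $O(\delta)$, and the integral equals $t\Delta p_t*w_0+O(\delta)$. The latter has norm of order one if $w_0$ varies on the scale $r$. So $|\nu_0-1|\le C\delta+o(1)$.

The integral in (4.2) is $O_\prec(1)$, so the first part of (H3) follows.

For the second part, let $w_0=\mathbf 1_x$ and $t_1=\mathfrak e_t^2t$. The function $w_{t_1}-q_{t_1}*w_0$ has $\ell^1$ norm $O_\prec(1)$ and range $(\mathfrak e_tr)^+$. By (2.6) its sum is $O_\prec(\gamma r)$. Its convolution with $q_{t-t_1}$ therefore has norm $O_\prec(\mathfrak e_tt^{-1/4})$. The first part of (H3), applied from time $t_1$, adds an error $O_\prec(\mathfrak e_t^2t_1^{-1/4})$, which is smaller. □

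### 4.2 Stationary averages

In this subsection $b^\pm=0$, $\beta=0$ and the frame is $(\nu_0,0,0)$.

**Proposition 4.3** *Theorem 1.1 holds. For every $f$ as in that theorem there are $a_0=\bar f(\rho)+o(1)$ and $a_1=\bar f'(\rho)+o(1)$ such that, for regular $h$,*

$$P^0_{R^2}(f-a_0-a_1u)=\tfrac12\bar f''(\rho)\,\varrho_{R^2}^2+O_\prec(N^{-\vartheta}R^{-1}).\tag{4.3}$$

*For $f=c$ one has $a_1-\nu_0\prec R^{-1/2}$.*

*Proof.* **Step I.** Let $L=rM\le R$ with $2\le M\le L^{1/240}$, and put $t=L^2-r^2$. We have $V_{\varrho_{r^2}^2}=2\varrho_{r^2}V_{\varrho_{r^2}}+O(r^{-3})$. Lemma 3.4 gives $P_t^0\varrho_{r^2}=\varrho_{L^2}+O_\prec(L^{-1/2-1/240})$. Combining these with (2.7), (H3) and (3.1), we obtain

$$P_t^0\varrho_{r^2}^2=\varrho_{L^2}^2+a+O_\prec(L^{-1-1/240}),\qquad a\prec r^{-1}.\tag{4.4}$$

**Step II.** Let $r_0=R^{1/1000}$. We claim that, for $r_0\le r\le R$,

$$P^0_{r^2}f=a_0+a_1P^0_{r^2}u+a_2\varrho_{r^2}^2+O_\prec(r_0^2r^{-1-1/240}),\tag{4.5}$$

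with coefficients $a_i\prec r_0^2$ depending on $r$.

For $r\le2r_0$ this holds with $a_i=0$. To pass from $r$ to $L$, use (4.4) for the quadratic term and Proposition 3.5 for the remainder. This changes each $a_i$ by $O_\prec(r_0^2r^{-1/240})$. A bounded number of steps reaches $R$.

Make the last step from one fixed scale to each $r\in[R/2,R]$. For these $r$ the $a_i$ then vary by $O_\prec(R^{-1/500})$, and the error in (4.5) is $O_\prec(R^{-1-1/500})$.

**Step III.** Let $\bar f_t(\rho)$ be the expectation in Theorem 1.1. It is continuous in $\rho$, by finite speed of propagation.

Take a profile that is flat of density $\rho+d$ on $[-R^+,R^+]$ and flat of density $\rho$ elsewhere, with $|d|\le4R^{-1/2}$. It is regular. By Lemma 2.2 and finite speed of propagation, we may replace it by the flat profile of density $\rho+d$ on $\mathbb Z$, at a negligible cost. Averaging (4.5) over $\upsilon$ gives

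$$\bar f_t(\rho+d)=a_0+a_1d+a_2d^2+O(N^{-2\vartheta}R^{-1}),\qquad R^2/4\le t\le R^2 .$$

So $\bar f_t(\rho)$ and its symmetric first and second difference quotients with step $t^{-1/4}$ are within $O(N^{-2\vartheta})$ of $a_0$, $a_1$ and $2a_2$.

These three quantities do not depend on $N$. By Step II they vary by $O(t^{-20\vartheta})$ over a dyadic range of times, locally uniformly in $\rho$. They therefore converge locally uniformly at this rate. The limits are continuous, and in the sense of distributions they are $\bar f$, $\bar f'$ and $\bar f''$. This proves that $\bar f\in\mathcal C^2$, and it gives (4.3).

Finally, for $f=c$, (4.3) and Lemma 3.3 give

$$\Theta_{2R^2}(x)-a_1=\sum_zD_xP^0_{2R^2}(c_z-a_0-a_1u_z)\prec R^{-1/2}.$$

Lemma 4.1 now gives $a_1-\nu_0\prec R^{-1/2}$, and hence $\bar c'\ge\frac12$. □

We need one exact identity. For the flat profile on $\mathbb Z$, the centred height is stationary in space. So (2.1) gives

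$$\frac d{dt}\mathbb Eh_t(0)^2=-2\,\mathbb E[(\eta_0-\rho)c]+2\,\mathbb Ec .$$

Lemma 2.3 shows that $\mathbb Eh_t(0)^2=o(t)$. Therefore

$$\overline{\eta_0c}\,(\rho)=(\rho+1)\,\bar c(\rho)\qquad\text{for all }\rho>0.\tag{4.6}$$

## 5 From small scales to the scale $r_\star$

### 5.1 A Boltzmann-Gibbs principle

We put

$$I(\ell)=\int_0^{\ell^2}m(s/2)(1+s)^{-1/4}ds\lesssim(\ell\wedge R)^{3/2}+Mm_0\ell^{1/2}.$$

**Lemma 5.1** *Assume $\mathbf H(r)$ and (3.4). Let $\tau$ be a stopping time before which $h$ is admissible at every site of one period. Let $\psi$ be deterministic, $t\le N^3$ and $\ell\le r$. Then on $\{t\le\tau\}$,*

$$\int_0^t\sum_z\psi(s,z)\,(Z\tilde f)_z(h_s)\,ds\prec\int_0^t\sum_z|\psi(s,z)|\,m(s\wedge\ell^2)\,ds+\big(\|\psi\|_{L^2}+\|\psi\|_\infty\big)I(\ell).$$

*Proof.* Write $(Z\tilde f)_z(h_s)$ as its conditional expectation at time $(s-\ell^2)\vee0$ plus a martingale increment. The conditional expectations give the first term.

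By Fubini's theorem the increments add up to one martingale. Its jump due to $e$ at time $s$ is

$$\int_0^{\ell^2}\sum_z\psi(s+s',z)\,\nabla_eP_{s'}(Z\tilde f)_z\,ds',$$

where $\psi$ is extended by zero. By Lemma 3.3 the gradient is $O_\prec(m(s'/2)(1+s')^{-3/4})$. It is negligible unless $e$ is within $(1+\sqrt{s'})^+$ of $z+vs'$.

Hence the jumps are $O_\prec(\|\psi\|_\infty I(\ell))$. By Young's inequality the bracket before $\tau$ is $O_\prec(\|\psi\|_{L^2}^2I(\ell)^2)$. □

### 5.2 The induction

We say that $\mathbf O(r)$ holds in a frame if, for some constant $a$, the functions

$$\tilde c=c-a-\nu u,\qquad\tilde j=j-(g+vu)/\gamma$$

satisfy (3.4) with $\beta=0$ and $m_0=1$. By (2.1),

$$h_t=q_t*h_0+\int_0^tq_{t-s}*d\mathcal N_s+\int_0^tq_{t-s}*(\nabla^+\tilde c+\gamma\tilde j)\,ds .\tag{5.1}$$

In the next two lemmas we assume $\mathbf H(r)$ and $\mathbf O(r)$ with $r\ge N^{1/3}$, and we let $r\le L\le rM\wedge r_\star$.

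**Lemma 5.2** *Lemma 2.3 extends to $t\le L^2$, with $h_0(x+vt)$ in place of $h_0(x)$. In particular, (H1) holds at the scale $L$.*

*Proof.* Let $t\ge N^{2/3}/2$. The first two terms of (5.1) satisfy the required bounds, by the heat kernel estimates and because the rates are $O(K)$ before $\tau_K$.

Split the last term $\mathcal R$ into dyadic pieces on which $1+t-s$ is of order $\ell^2$. Apply Lemma 5.1 to each piece, at the scale $\ell\wedge r$. For $\tilde c$ the test function has $L^1$ norm $O(\ell)$ and $L^2$ norm $O(\ell^{-1/2})$. So this piece is $O_\prec(M^2+R\mathbf 1_{\ell\le R^3})$. The piece for $\tilde j$ has an additional factor $\gamma\ell$. Taking a difference between $x$ and $y$ gains a factor $1\wedge|x-y|/\ell$. Hence

$$\mathcal R\prec R+M^2\gamma\sqrt t,\qquad\mathcal R(x)-\mathcal R(y)\prec R+M^2\gamma\,(|x-y|\wedge L).$$

These bounds are smaller, by a power of $N$, than $t^{1/4}$ and $(N^{1/3}+|x-y|)^{1/2}$ respectively. So the constants hidden in $\prec$, which depend on $K$, do not matter.

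This proves the bound on the displacement. It also gives $[h_t]_{N^{1/3}}\le N^{C\epsilon}(K_1+\sqrt K)$, with $C$ independent of $K$ and $K_1$. Use the latter bound at time $t-N^{2/3}/2$, and apply Lemma 2.3 on the remaining interval. □

**Lemma 5.3** *Properties (H2) and (H3) hold at the scale $L$.*

*Proof.* Let $r^2\le t\le L^2$ and $\mathfrak e=N^{-\varsigma}$. Divide $[0,t]$ into $n\le2M^2$ equal steps of length $t_1\in[r^2/2,r^2]$. By Lemma 5.2, w.o.p. the profile is regular at the start of every step, and otherwise we kill $w$. Write

$$w_{k+1}=Qw_k+E_kw_k,\qquad Q=q_{t_1}*\cdot\,,$$

and let $\mathbb E_k$ be the conditional expectation at the start of step $k$.

*The mean of $E_k$.* By (2.7), the kernel of $\mathbb E_kE_k$ is the $V$ of $P_{t_1}h-q_{t_1}*h$. We compute it by taking expectations in (5.1). By Lemma 3.3 and Schur's test, the kernels of $V_{P_s\tilde c}$ and $V_{P_s\tilde j}$ have operator norms $O_\prec(m(s/2)(1+s)^{-1/4})$. Therefore

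$$\|\mathbb E_kE_k\|\prec(r^{-1}+\gamma)I(r)\prec MN^{-\kappa/2}\le M^{-2}\mathfrak e^2 .\tag{5.2}$$

*The size of $E_k$.* Let $\omega$ be either constant, or a smoothed version of $e^{|x|/(\sqrt t+r^+)}\wedge N^p$ with $p$ fixed, centred at a point that moves with velocity $-v$. Let

$$\mathcal D(w)=\frac1r\sum_{|x-y|\le r}\omega(x)\,|w(x)-w(y)|^2 .$$

Up to negligible errors, $E_k$ has range $r^+$ in the moving frame and annihilates constants. On each block of length $r^+$ we may therefore subtract from $w$ its local average. Then (H3) gives

$$\mathbb E_k\|E_kw\|_\omega^2\prec\mathfrak e^4\,\mathcal D(w),\tag{5.3}$$

up to a negligible multiple of $\|w\|^2$. The bound (5.2) also holds in the weighted norm, because $\omega$ is essentially constant on blocks.

*The recursion.* The difference $Q(w^2)-(Qw)^2$ is a variance. Hence, for some $c_0>0$,

$$\|Qw\|_\omega^2\le(1+C/n)\|w\|_\omega^2-c_0\mathcal D(w).$$

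Together with (5.2) and (5.3), this gives

$$|\!|\!|w_{k+1}|\!|\!|_\omega^2\le(1+C/n)\,|\!|\!|w_k|\!|\!|_\omega^2-\tfrac12c_0\,\mathbb E\mathcal D(w_k).$$

So $|\!|\!|w_n|\!|\!|_\omega^2+\sum_k\mathbb E\mathcal D(w_k)\le C\|w_0\|_\omega^2$. Since $p$ is arbitrary, this proves (H2).

Now take $\omega=1$ in the identity

$$w_n-Q^nw_0=\sum_kQ^{n-k-1}E_kw_k .$$

The conditional means add up to $O_\prec(\mathfrak e^2\|w_0\|)$ by (5.2). The centred terms are orthogonal, and by (5.3) they obey the same bound. This is the first part of (H3).

For the second part, let $w_0=\mathbf 1_x$ and apply the first part from time $r^2/2$. The error is $O_\prec(\mathfrak e^2r^{-1/2})=O_\prec(\mathfrak et^{-1/4})$. At time $r^2/2$ the function $w-q*w_0$ has $\ell^1$ norm $O_\prec(\mathfrak e)$, by (H2) and (H3). So its evolution under $q$ also has norm $O_\prec(\mathfrak et^{-1/4})$. □

**Proposition 5.4** *There is a frame in which $\mathbf H(r_\star)$ and $\mathbf O(r_\star)$ hold. In this frame $\nu=\bar c'(\rho)+o(1)$ and $a=\bar c(\rho)+o(1)$.*

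*Proof.* Propositions 4.2 and 4.3, the bound (4.1) and Corollary 3.6 give a frame with both properties at the scale $N^{1/3}$. In it $\nu-\nu_0\prec R^{-1/2}$.

Suppose that both properties hold at the scale $r$. Lemmas 5.2 and 5.3 give $\mathbf H(L)$ for $L=rM\wedge r_\star$. Corollary 3.6 then gives $\mathbf O(L)$, after changing $\nu$, $v$ and $g$ by $O_\prec(r^{-1/2})$, $O_\prec(\gamma r^{-1/2})$ and $O_\prec(\gamma/r)$.

For $t\le L^2$, these changes move the characteristic by less than $\sqrt t$ and the height by less than $t^{1/4}$. They alter $q_t$ by a relative amount

$$O_\prec(r^{-1/2}+\gamma Lr^{-1/2})=O_\prec(N^{-2\varsigma}).$$

So $\mathbf H(L)$ persists in the new frame. For $t\le N^{2/3}$ it holds directly by Proposition 4.2. A bounded number of steps reaches $r_\star$. □

## 6 Proof of the main convergence result

We work in the frame of Proposition 5.4. Suppose first that $\lambda\ne0$, and let $\beta=\gamma\lambda/\alpha$.

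### 6.1 The equation for $Z$

Where the truncation is inactive,

$$\mathcal LZ(x)=Z(x)\big(c_{(x+1,-)}(e^\beta-1)+c_{(x,+)}(e^{-\beta}-1)-\beta g\big).$$

Using $Z(x+1)=Z(x)e^{\beta u(x+1)}$, we write this as

$$\mathcal LZ=\beta\nabla^+(Zc)+\beta\gamma\,ZG,$$

where $G$ is a local function. On regular configurations $G=G^0+O_\prec(\gamma)$, with

$$G^0=j-\frac\lambda\alpha\Big(u_1c_1-\frac{c_0+c_1}2\Big)-\frac g\gamma .$$

By (4.6), the stationary average of $G^0$ at density $\rho'$ is

$$\bar j(\rho')-\frac\lambda\alpha(\rho'-\rho_N)\,\bar c(\rho')-\frac g\gamma .$$

Its second derivative at $\rho$ is $O(1/N)$, by the choice of $\alpha$ and $\lambda$.

Up to time $R^2$, the weight $Z$ and the asymmetry affect expectations by $O_\prec(\gamma R^2)=O_\prec(R^{-8})$, by (H1) and (4.1). So Proposition 4.3 and Corollary 3.6 give bounded constants for which

$$\tilde G=G-a_0-a_1\hat u,\qquad\tilde c^\beta=c-a_0'-a_1'\hat u$$

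satisfy (3.4) at the scale $r_\star$. For $\tilde G$ this holds with $m_0=N^{-\vartheta}$, and for $\tilde c^\beta$ with $m_0=1$. Moreover $a_1'\to\alpha$. Since $\beta Z\hat u=\nabla^-Z$, we obtain

$$dZ=\big(\alpha_N\Delta Z+v_N\nabla^-Z+\chi Z+\beta\nabla^+(Z\tilde c^\beta)+\beta\gamma Z\tilde G\big)\,dt+d\mathcal M,\tag{6.1}$$

where $\alpha_N=a_1'+\beta a_0'$, $v_N=\beta a_0'+\gamma a_1$ and $\chi=\beta\gamma a_0$. The martingales $\mathcal M(x)$ are orthogonal, and

$$d\langle\mathcal M(x)\rangle=(1+O(\gamma))\,\beta^2Z(x)^2(c_x+c_{x+1})\,dt .$$

We next remove $\chi$. For flat data, (H1) gives $\mathbb EZ_t(0)=1+o(1)$ for $t\le r_\star^2$. Take expectations in (6.1). The gradient terms vanish by translation invariance, and the term with $\tilde G$ integrates to $o(1)$ by (3.4). Hence $\chi r_\star^2=o(1)$.

Replacing $g$ by $g+\chi/\beta$ therefore multiplies the observables in (3.4) by bounded factors, and it does not affect spatial increments of $h$. So we may assume that $\chi=0$. We then set $C_N=\gamma N^2g$.

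### 6.2 The error terms and regularity

Fix $A,T>0$ and put $K=N^{C'\epsilon}$, with $C'$ large. Let $\tau$ be the minimum of $TN^2$, of $\tau_K$ and of the first time at which $\|\beta h\|_\infty>A$. Let $\hat q$ be the kernel of $\alpha_N\Delta+v_N\nabla^-$ on the circle, and write (6.1) in mild form.

For $\tilde G$ we apply Lemma 5.1 with $\ell=r_\star$ and $\psi=\beta\gamma\hat q$. This test function has $L^1$ norm $O(N)$, $L^2$ norm $O(N^{-1/2})$ and supremum $O(N^{-1})$. The contribution is therefore

$$O_\prec\Big(MN^{1-\vartheta}r_\star^{-1}+R^2N^{-1}+N^{-1/2}\big(R^{3/2}+MN^{-\vartheta}r_\star^{1/2}\big)\Big)=O_\prec(N^{-3\kappa}).$$

For $\tilde c^\beta$ we split dyadically, as in Lemma 5.2. The contribution is $O_\prec(\gamma(R+MN/r_\star))$, which is smaller. Thus, for $t\le\tau$,

$$Z_t=\hat q_t*Z_0+\int_0^t\hat q_{t-s}*d\mathcal M_s+O_\prec(N^{-3\kappa}).\tag{6.2}$$

Before $\tau$, the function $Z$ is bounded above and below and the rates are $O(K)$. So the first two terms in (6.2) have spatial increments at most $N^{C\epsilon}\gamma\sqrt K\,|x-y|^{1/2}$, with $C$ independent of $K$. The error in (6.2) changes $h$ by $O_\prec(N^{1/2-3\kappa})$, which is smaller than $r_\star^{1/2}$ by a power of $N$. Hence $[h_t]_{r_\star}\le N^{C\epsilon}\sqrt K$.

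Apply Lemma 5.2 from time $(t-r_\star^2)\vee0$. It gives $[h_t]_1\le N^{C\epsilon}\sqrt K$, again with $C$ independent of $K$. This is below $K/2$ if $C'$ is large. Consequently $\tau<\tau_K$ w.o.p.

### 6.3 Identification of the limit

Before $\tau$, averages of $\eta$ over $N^{1/10}$ or more sites are bounded by a constant. In the stochastic integral in (6.2), the time lags below $N^{1/2}$ contribute $O_\prec(\gamma N^{1/8})$. For larger lags the kernel varies slowly, so the rates may be replaced by these averages.

The Burkholder-Davis-Gundy inequality then gives the usual Hölder moment bounds, uniformly in $N$. So the stopped processes

$$(t,x)\mapsto Z_{N^2t}(Nx-v_NN^2t)$$

are tight, and their limits are continuous.

Test (6.1) against a smooth function in the moving frame. The error terms vanish, by Lemma 5.1 as above.

For the bracket, write $c=a+\nu u+\tilde c$. Macroscopic space-time averages of $u$ vanish by regularity, and those of $\tilde c$ vanish by Lemma 5.1. Also $a\to\bar c(\rho)$. Since $Z$ is asymptotically continuous, we may replace $c_x+c_{x+1}$ by $2\bar c(\rho)=\sigma^2$ in the bracket.

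Every limit therefore solves the martingale problem for

$$\partial_t\mathcal Z=\alpha\,\partial_x^2\mathcal Z+\frac{\lambda\sigma}\alpha\,\mathcal Z\xi,\qquad\mathcal Z_0=e^{\lambda H_0/\alpha},$$

as long as $|\log\mathcal Z|<A-1$. A continuous solution of this problem has the law of the unique mild solution [Wal86, BG97], and that solution is strictly positive [Mue91]. Letting $A\to\infty$ removes the stopping. Taking logarithms proves Theorem 1.2 for $\lambda\ne0$.

If $\lambda=0$, take $\beta=0$ and use (2.1) for $\gamma h$ in place of (6.1), with $G=j-g/\gamma$. Since $\bar j''(\rho)=0$, the estimates above apply unchanged, and the limit solves the linear equation. □
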